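# Partitions inside a large shape: Stanton's unimodality conjecture for all large staircases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stanton conjectured in 1990 that the partitions inside a staircase, counted by size, form a unimodal sequence. Equivalently, the Carlitz–Riordan $q$-Catalan polynomials are unimodal. We prove this for all sufficiently large staircases. More generally, we prove unimodality, and log-concavity away from the two ends, for every large shape that is not too thin. In particular, almost every partition is unimodal.

## 1. Introduction

For a partition $\lambda$, let $a_n$ be the number of partitions $\mu\subseteq\lambda$ with $|\mu|=n$. Call $\lambda$ *unimodal* if $(a_n)$ is unimodal. For the staircase $(k,k-1,\dots,1)$, the reversed sequence counts Dyck paths of semilength $k+1$ by area.

**Previous results.** Rectangles are unimodal by Sylvester's theorem. Stanton [St] proved unimodality for shapes with at most three rows and found non-unimodal shapes, such as $(8,8,4,4)$. He conjectured that staircases, and more generally self-conjugate shapes, are unimodal, and he checked staircases with $k\le22$. See [BV] for a recent account.

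Zbarsky [Z] proved unimodality when $2\lambda_1\ge|\lambda|$, and for long near-rectangular shapes with a fixed number (at least five) of rows. He conjectured that all but finitely many shapes with at least five rows and columns are unimodal. For general $\lambda$, Björner and Ekedahl [BE] proved that $(a_n)$ increases up to $|\lambda|/2$.

For staircases, the local limit theorem of [DKW] gives the size of the largest coefficient [BV], but does not compare consecutive coefficients. For rectangles, log-concavity has been proved in central windows [CJZ, O].

**New results.** Let $N=\lambda_1+\lambda_1'$, let $d$ be the side of the Durfee square of $\lambda$, and put $\delta=10^{-4}$.

**Theorem 1.** *There is an absolute constant $N_0$ such that, if $N\ge N_0$ and $d\ge N^{1-\delta}$, then $\lambda$ is unimodal and*
$$a_n^2\ge a_{n-1}a_{n+1}\tag{1}$$
*for $26\le n\le|\lambda|-N^{1/5}$.*

Nothing else is assumed about the boundary of $\lambda$. The number 26 is best possible.

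**Corollary 2.**

1. *Every sufficiently large staircase is unimodal and satisfies (1) for all $26\le n<|\lambda|$.*
2. *For some $c>0$, all but a fraction $O(e^{-n^c})$ of the partitions of $n$ are unimodal. The same holds for self-conjugate partitions of $n$.*
3. *Let $a$ be large and $a\le b\le a^{1+\delta/2}$. The area sequence of rational Dyck paths in an $a\times b$ box is unimodal. The coefficients of $\binom{a+b}{a}_q$ satisfy (1) for $26\le n\le ab-26$.*

We do not compute $N_0$, so finitely many staircases remain undecided. Thin self-conjugate shapes are not covered.

**Method.** Melczer, Panova and Pemantle [MPP] treat rectangles by tilting the measure until the desired size is typical, and then proving a local limit theorem sharp enough to control differences. We follow this plan. For a general shape, however, the tilted measure has no product structure, and its limit need not be Gaussian.

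We therefore take two independent tilted paths and condition on their sum, a device familiar from correlation inequalities and cluster swapping [Sh]. Their difference is a random walk in a symmetric corridor. We prove a second-order local limit theorem at the centre of its area distribution, without identifying the limit law.

**Standard tools.**

- *Lattice inequalities* [AS, H]. Give paths a weight $\nu$ that is a product of one-site factors. Then $\nu(\mathcal A)\nu(\mathcal B)\le\nu(\mathcal A\wedge\mathcal B)\nu(\mathcal A\vee\mathcal B)$ (Ahlswede–Daykin). The law obtained by restricting $\nu$ to the paths between a floor and a ceiling increases stochastically with the floor and the ceiling. We call this *comparison*. The law is also monotone in an exponential tilt by area.
- *Log-concavity* [SW]. Marginals of log-concave functions are log-concave (Prékopa). Say that a real random variable has *type $V$* if it is constant or has a density $f$ with $f(x)e^{x^2/(2V)}$ log-concave. Types add under independent sums, and type $V$ is preserved by weak limits.
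- *Bridges.* A *free bridge* is a uniform $\pm1$ path with prescribed endpoints. We use the invariance principle and Hoeffding's inequality for free bridges. The height of a uniform Dyck path at distance $n$ from an endpoint has $L^p$ norm at most $C_p\sqrt n$.
- *The partition function* [DP]. We have $p(n)^2\ge p(n-1)p(n+1)$ for $n\ge26$, but not for $n=25$. For large $n$, the ratio of the two sides is at least $1+cn^{-3/2}$. Also $\log p(n)=\pi\sqrt{2n/3}+O(\log(n+2))$.

Throughout, $N$ is large and $M=\lceil N^\delta\rceil$, so $d\ge N/M$. The letters $c,C$ denote positive absolute constants. A quantity is *negligible* if it is $O(e^{-N^c})$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

## 2. Tilting and two copies

Let $r=\lambda_1'$. Encode $\mu\subseteq\lambda$ by a word with $r$ ones and $N-r$ zeros, in which the parts of $\mu$ are the numbers of zeros preceding each one. Let $h_x$ be the number of ones among the first $x$ letters, and let $g$ be the corresponding path for $\lambda$. Then $\mu\subseteq\lambda$ means $h\ge g$, and
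$$X:=|\lambda|-|\mu|=\sum_x(h_x-g_x).$$
Exchanging a zero with a later one is always allowed, and increases $X$ by their distance. The Durfee size of $\mu$ equals the number of zeros among the first $r$ letters. It also equals the number of ones among the remaining letters.

For real $t$, give $h$ probability proportional to $e^{-tX}$. Write $P(m)=\mathbb P(X=m)$ and $\Phi(\theta)=\mathbb Ee^{\mathrm i\theta X}$. Call $t$ *admissible* if $t\ge-M^2/N$ and $\mathbb EX\ge N^{1/5}$. Put
$$T=\max\{1,\min(N,1/|t|)\},\qquad \theta_0=\frac1{TM^4},\qquad\theta_1=\frac1{TM^5}.$$

Take independent copies $h,h'$ and condition on $s=h+h'$. This determines the positions $x_1<\dots<x_K$ where their letters differ. Put $x_0=0$ and $x_{K+1}=N+1$. For $0\le k\le K$, define
$$D_k=h_{x_k}-h'_{x_k},\qquad b_k=\min_{x_k\le x<x_{k+1}}(s_x-2g_x),\qquad w_k=(x_{k+1}-x_k)\mathbf 1_{b_k>0}.$$
Then $b_0=b_K=0$, $b_k\equiv k\pmod 2$, and $\sum w_k\le N$.

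Given $s$, the tilt is constant. Hence $D$ is uniform among the $\pm1$ paths in the *corridor* $|D_k|\le b_k$, and
$$A:=X-X'=\sum_kw_kD_k.$$
Given $|D|$, the signs of its excursions are independent and uniform. In particular, $\mathbb E[D_kD_l\mid s]\ge0$, and $\varphi(\theta)=\mathbb E[e^{\mathrm i\theta A}\mid s]$ is real and even.

Write $W(J)=\sum_{k\in J}w_k$, and define the 1-Lipschitz function
$$\rho(k)=\min_j\,(b_j^2+|k-j|).$$
Call $s$ *good* if the following three conditions hold.

- **(G1)** $w_k\le TM$ for all $k$.
- **(G2)** Whenever $M\le\ell\le\rho(k)/10$, the weights $W[k-\ell,k)$ and $W[k,k+\ell)$ are within a factor 14 of each other.
- **(G3)** $\mathbb E[A^2\mid s]\ge1/(2\theta_1^2)$.

**Proposition 3.** *Uniformly in admissible $t$, the sum $s$ is good w.o.p., and $\Phi(\theta)$ is negligible for $\theta_0\le|\theta|\le\pi$.*

**Proposition 4.** *If $s$ is good and $\chi(\theta)$ is any of $1$, $\cos\theta$, $1-\cos2\theta$, then*
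$$\int_{-\theta_0}^{\theta_0}\chi(\theta)\varphi(\theta)\,d\theta\ge N^{-5}.$$

We prove Proposition 3 in Sections 4–5 and Proposition 4 in Section 6.

## 3. Deduction of the main results

### The bulk

Let $2N^2/M^4\le n\le|\lambda|-N^{1/5}$ and $m=|\lambda|-n$. Choose $t$ with $\mathbb EX=m$. At tilt $-u<0$, comparison with unrestricted partitions gives
$$\mathbb E|\mu|\le\sum_j \frac{j}{e^{uj}-1}\le\frac{\pi^2}{6u^2}.$$
Taking $u=M^2/N$ shows that $t$ is admissible.

For each integer $k$,
$$\mathbb E[\varphi(\theta);\,X+X'=k]=\frac1{2\pi}\int_{-\pi}^{\pi}e^{-\mathrm ik\psi}\Phi(\psi+\theta)\Phi(\psi-\theta)\,d\psi .$$
This is negligible for $\theta_0\le|\theta|\le\pi/2$, because one of $\psi\pm\theta$ is then at distance at least $\theta_0$ from $2\pi\mathbb Z$.

Since $A\equiv X+X'\pmod2$, Fourier inversion gives, for $j\equiv k\pmod 2$,
$$P\Big(\frac{k+j}2\Big)P\Big(\frac{k-j}2\Big)=\frac1\pi\,\mathbb E\Big[\int_{-\theta_0}^{\theta_0}\cos(j\theta)\varphi(\theta)\,d\theta;\ X+X'=k\Big]+\text{negligible}.$$
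The two propositions now give a negligible $\varepsilon$ such that
$$P(m)^2-P(m-1)P(m+1)\ge N^{-6}P(m)^2-\varepsilon,\tag{2}$$
and, for all $m',m''$,
$$P\Big(\Big\lfloor\frac{m'+m''}2\Big\rfloor\Big)P\Big(\Big\lceil\frac{m'+m''}2\Big\rceil\Big)\ge N^{-6}P(m')P(m'')-\varepsilon.\tag{3}$$

It remains to bound $P(m)$ from below. The mean $m$ is an integer, so $\mathbb P(X\le m)$ and $\mathbb P(X\ge m)$ are both at least $1/(|\lambda|+1)$. Hence there are $m_1\le m\le m_2$ with $P(m_1),P(m_2)\ge N^{-4}$.

Let $S_0=\{m_1,m_2\}$. Let $S_{j+1}$ consist of the floors and ceilings of midpoints between an element of $S_0$ and an element of $S_j$. The largest gap is at least halved at each step until it is 1, so $m\in S_j$ for some $j=O(\log N)$. By (3) and induction, $P\ge N^{-4-11j}$ on $S_j$ for such $j$. Thus $P(m)\ge e^{-C\log^2N}$, and the right side of (2) is positive. Since $P(m)$ is proportional to $a_{|\lambda|-m}e^{-tm}$, this proves (1).

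### The lower end

For $n\le d$ we have $a_n=p(n)$. For $d<n\le3N^2/M^4$, a partition of $n$ not contained in $\lambda$ has a row or column longer than $d$. Hence
$$0\le p(n)-a_n\le2n\,p(n-d)\le N^Ce^{-cM}p(n).$$
The stated facts about $p(n)$ give (1) for $26\le n\le2N^2/M^4$.

### The upper end

Write $\bar a_m=a_{|\lambda|-m}$, and let $\kappa$ be the number of removable corners of $\lambda$. We claim that $\bar a_{m+1}\ge\bar a_m$ for $m\le N^{1/4}$.

If $\kappa\ge2m+1$, counting cover relations gives $(\kappa-m)\bar a_m\le(m+1)\bar a_{m+1}$, which suffices. Otherwise, conjugate so that $\lambda_1\ge N/2$. Some $i$ then has $\lambda_i-\lambda_{i+1}\ge N/(4m)>m$. Removing a box from row $i$ is the required injection.

So the ratios $a_{n+1}/a_n$ are at least 1 for $n\le25$, are non-increasing for $25\le n\le|\lambda|-N^{1/5}$, and are at most 1 afterwards. This proves Theorem 1. ∎

### Proof of Corollary 2

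For the staircase, $\kappa=N/2$. Let $1\le m\le N^{1/5}+1$. In removing $m$ boxes, remove the corners of $\lambda$ first. Every later box lies immediately above or to the left of a box already removed. Hence
$$\binom\kappa m\le\bar a_m\le\sum_j\binom\kappa{m-j}(2m)^j=\binom\kappa m\big(1+O(m^2/\kappa)\big).$$
Now $\binom\kappa m^2\ge(1+1/m)\binom\kappa{m-1}\binom\kappa{m+1}$ and $m^3=o(\kappa)$. Part 1 follows.

Since $|\lambda|\le dN$, Theorem 1 applies to every partition of a large $n$ with $N\le n^{1/2+\delta/4}$. Deleting the first hook leaves a partition of $n-N+1$. So the asymptotics of $\log p(n)$ show that the remaining partitions form a fraction $O(e^{-n^c})$. The same argument applies to self-conjugate partitions, whose number is $\exp(\pi\sqrt{n/6}+O(\log n))$.

Part 3 follows from Theorem 1 and the symmetry of Gaussian coefficients. ∎

## 4. Smoothing

An *excursion of $h$ above $g$* is a maximal interval on which $h>g$. Lowering $h$ by one on a specified excursion is an injection. So, for $t>0$,
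$$\mathbb P(\text{a given interval of $j$ points is an excursion above }g)\le e^{-tj}.\tag{4}$$
For $t<0$, the same bound with $|t|$ holds for excursions below the highest path, $\min(x,r)$. If $|t|\ge1/N$, then w.o.p. all excursions of the relevant kind have fewer than $TM$ points.

Divide the word into intervals $B$, called *cells*, and let $\mathcal F$ record the heights at the division points. Given $\mathcal F$, the areas $X_B=\sum_{x\in B}(h_x-g_x)$ are independent. Let $\Phi_B$ be their conditional characteristic functions.

**Lemma 5.** *For admissible $t$ and $\theta_1\le\theta\le\pi$, there is a deterministic division into cells such that, w.o.p.,*
$$\Sigma:=\sum_B(1-|\Phi_B(\theta)|)\ge M.$$

*Proof.* Let $\nu$ be a measure on pairs of configurations of $B$, with both marginals at most the conditional law. Then
$$\int|e^{\mathrm i\theta X_B(\omega)}-e^{\mathrm i\theta X_B(\omega')}|^2\,d\nu\le4(1-|\Phi_B|^2)\le8(1-|\Phi_B|).\tag{5}$$

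Call $B$ *flexible* if $\mathcal F$ allows more than one configuration in it. Each configuration then has between 1 and $|B|$ neighbours differing from it by one box. Give each ordered neighbouring pair the smaller of its two probabilities, divided by $|B|$. By (5), a flexible cell satisfies
$$1-|\Phi_B(\theta)|\ge c\theta^2e^{-|t|}/|B|.\tag{6}$$

**Case 1: $t\ge N^{-1/50}$.** Every excursion above $g$ contains one of the $\kappa$ corners, which are the occurrences of 01 in $g$. An excursion with $j$ points has area at most $j^2$. By (4),
$$N^{1/5}\le\mathbb EX\le\kappa\sum_jj^3e^{-tj}\le C\kappa e^{-t}T^4.$$

Use division points spaced $L=\lceil10TM\rceil$ apart. Choose the offset so that at least half of the corners are farther than $TM$ from all interior division points.

W.o.p., the cell of every such corner is flexible. Indeed, if $h=g$ at the corner, then $h$ can be raised there. Otherwise the excursion through the corner lies inside the cell and can be lowered. So at least $\kappa/(2L)$ cells are flexible, and
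$$\Sigma\ge c\theta_1^2\kappa e^{-t}L^{-2}\ge cN^{1/5}T^{-8}M^{-12}\ge M.$$

**Case 2: $-M^2/N\le t<N^{-1/50}$.** Here $T\ge M^{199}$ and $|t|\le1/T$.

*Step 1: w.o.p., $\mu$ has Durfee size at least $N/M^3$.* By monotonicity we may take $t=-M^2/N$, with weights $e^{t|\mu|}\le1$. Put $k=\lfloor N/(10M^2)\rfloor\le d$. The partitions inside the $k\times k$ square have total weight at least $\binom{2k}ke^{-k/10}\ge e^{k/2}$. Only $(N+1)^{2N/M^3}=e^{o(k)}$ or fewer partitions inside $\lambda$ have Durfee size below $N/M^3$.

*Step 2: the density of ones cannot rise quickly.* Let the interval $J$ precede the interval $J'$, with both inside an interval of length $\Delta$. Let $z,o$ and $z',o'$ be their numbers of zeros and ones, and put $m_0=M^{23}$. We claim that w.o.p., for all such pairs,
$$(z-m_0)_+(o'-m_0)_+\le e^{\Delta/T+M^{-22}}(o+m_0)(z'+m_0).\tag{7}$$
Let $P_i$ be the probability of the counts $(z-i,o+i,z'+i,o'-i)$. Counting exchanges of a zero in $J$ with a one in $J'$ gives
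$$P_{i+1}(o+i+1)(z'+i+1)\ge e^{-\Delta/T}P_i(z-i)(o'-i).$$
If the counts violate (7), then $P_{i+1}\ge e^{M^{-22}}P_i$ for $i<m_0$. Hence $P_0\le e^{-M}$, and a union bound proves the claim.

*Step 3: a stretch containing both letters.* Assume the events of Steps 1 and 2. Cut the word into segments $J_i$ of length $T'=\lceil T/M^4\rceil$, ignoring the remainder.

By Step 1, there are indices $a\le b-2$ such that zeros have density at least $M^{-3}/2$ in $J_a$, and ones have at least this density in $J_b$. Let $i\in[a,b-2]$ be the last index with zero density at least $M^{-3}/2$. Then ones have density at least $M^{-3}/2$ in $J_{i+2}$ or in $J_{i+3}$.

Put $S=J_{i+1}$. Apply (7) to a subinterval of $S$ paired with each of these two segments. This shows that *both letters have density at least $M^{-4}$ in every subinterval of $S$ of length at least $M^{30}$.*

*Step 4: choice of cells.* If $\theta\ge M^{-30}$, use cells of length $3M^{30}$. Each cell inside $S$ contains a zero before a one, so it is flexible. By (6), $\Sigma\ge cT'M^{-120}\ge M$.

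If $\theta<M^{-30}$, use cells of length $3\ell$, where
$$\ell_0=\lfloor T'/M^{22}\rfloor,\qquad\ell=\min(\ell_0,\lfloor1/\theta\rfloor),\qquad q=\min(M^{21},\lfloor1/(\theta\ell)\rfloor).$$
Within a cell, exchange $q$ zeros of the first third with $q$ ones of the last third. This raises $X_B$ by an amount in $[q\ell,3q\ell]$ and changes the probability by a factor of at most 2.

Let $z,o$ and $z',o'$ be the counts in these two thirds. There are $n_+=\binom zq\binom{o'}q$ such moves, and each outcome has at most $n_-=\binom{o+q}q\binom{z'+q}q$ preimages. Give each move the probability of its source divided by $2\max(n_+,n_-)$. Since $\theta q\ell\le1$, (5) gives
$$1-|\Phi_B|\ge c(\theta q\ell)^2\,\mathbb E[\xi_B\mid\mathcal F],\qquad\xi_B=\min(1,n_+/n_-).$$
By Markov's inequality, a deterministic lower bound on $\sum\xi_B$ that holds w.o.p. also holds w.o.p. for $2\sum\mathbb E[\xi_B\mid\mathcal F]$. There are at least $cM^{22}$ cells inside $S$.

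If $\ell<\ell_0$, then $q=1$, $\theta\ell\ge1/2$, and $\xi_B\ge cM^{-8}$ for these cells. So $\Sigma\ge cM^{14}\ge M$.

If $\ell=\ell_0$, then $\theta q\ell\ge cM^{-10}$. Let $u_j=\log(o/z)$ for the successive thirds inside $S$. Step 3 gives $|u_j|\le4\log M$, and (7) gives $u_{j+1}\le u_j+CM^{-22}$. So $(u_j)$ has total variation $O(\log M)$. In at least half of the cells inside $S$, the values for the first and last thirds therefore differ by $O(M^{-22}\log M)$. For those cells,
$$\frac{n_+}{n_-}\ge\Big(\frac{(z-q)(o'-q)}{(o+q)(z'+q)}\Big)^q\ge\exp\Big(-\frac{Cq\log M}{M^{22}}-\frac{Cq^2M^4}{\ell_0}\Big)\ge\frac12 .$$
Thus $\Sigma\ge cM^2\ge M$. ∎

## 5. Proof of Proposition 3

The bound on $\Phi$ follows from Lemma 5 and $|\Phi(\theta)|\le\mathbb Ee^{-\Sigma}$.

**(G3).** Use the cells for $\theta_1$, and put $A_B=X_B-X_B'$. Since $e^{-y^2}\le(2+\cos y)/3$, conditioning on $h'$ and $\mathcal F$ gives
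$$\mathbb E\exp\Big(-\theta_1^2\sum_B A_B^2\Big)\le\mathbb Ee^{-\Sigma/3}.$$
So the event $\theta_1^2\sum A_B^2\le1$ has negligible probability.

The $D_k$ are nonnegatively correlated given $s$, so $\mathbb E[\sum A_B^2\mid s]\le\mathbb E[A^2\mid s]$. If $s$ violates (G3), that event therefore has conditional probability at least $1/2$. Hence (G3) holds w.o.p.

**(G1).** This is trivial if $|t|<1/N$. Otherwise suppose $w_k>TM$, so that $b_k>0$. Then $\mathbb P(D_k\ne0\mid s)\ge1/3$. This is clear for odd $k$. For even $k$, compare $|D|$ with the path pinned to zero at $k\pm2$.

When $D_k\ne0$, on $w_k$ consecutive points one copy is strictly above $g$ and the other is strictly below the highest path. By (4) and its analogue for $t<0$, this has negligible probability.

**(G2).** Suppose $s$ violates (G2) at $(k,\ell)$. The positions $x_{k+j\ell}$, $-2\le j\le2$, delimit four consecutive half-open intervals $J_1,\dots,J_4$ of letters. The lengths of $J_2$ and $J_3$ differ by a factor greater than 14, and the following event holds:
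$$E:\quad\text{the two words differ in exactly $\ell$ places in each $J_i$.}$$

On $[k-2\ell-1,k+2\ell]$ we have $b\ge\sqrt\rho\ge2\sqrt\ell$. Given $s$, we have $|D|\le\sqrt\ell$ on this interval with probability at least $cN^{-2}$. To see this, compare $|D|$ with the absolute value of a free bridge, and require that bridge to vanish just outside both ends of the interval. When $|D|\le\sqrt\ell$ there, both paths are at least $\sqrt\ell/2$ above $g$ along $J=\bigcup J_i$.

Let $Z$ and $Z'$ be the minima of $h-g$ and $h'-g$ along $J$, including both endpoint heights. By a union bound, it suffices to prove the following for fixed $\ell\ge M$ and fixed intervals with such a length ratio:
$$\mathbb P(E,\ Z\ge\sqrt\ell/2,\ Z'\ge\sqrt\ell/2)\le e^{-c\sqrt\ell}.\tag{8}$$

Condition on both words outside $J$. Let $Q,Q'$ be the tilted laws inside $J$ with the wall $g$ removed. The true laws are $Q(\cdot\mid Z\ge0)$ and $Q'(\cdot\mid Z'\ge0)$.

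As in [MPP], $Q$ is a conditioned product measure with log-linear parameters. The letters are independent Bernoulli variables with odds $p_x/(1-p_x)=e^{u+tx}$, conditioned on their sum. The law of that sum is log-concave, so we can choose $u\in[-\infty,\infty]$ to make the prescribed sum a mode. The conditioning then costs a factor of at most $N+1$. Choose $u'$ likewise.

Under the product laws, the two letters at $x$ differ with probability
$$\gamma_x=\frac{(e^u+e^{u'})e^{tx}}{(1+e^{u+tx})(1+e^{u'+tx})}\ge p_x(1-p_x).$$
This sequence is log-concave, also for infinite $u$ or $u'$. So its partial sums are log-concave.

If all four sums $\sum_{J_i}\gamma_x$ lay in $[\ell/2,2\ell]$, concavity of the logarithm of the partial sums would give
$$\frac{\log(9/8)}{|J_3|}\le\frac{\log5}{|J_2|}.$$
Then $|J_2|<14|J_3|$, and symmetrically $|J_3|<14|J_2|$. So some sum lies outside $[\ell/2,2\ell]$.

Put $\Lambda=\max(\ell,\sum_J\gamma_x)$. The Chernoff and Bernstein inequalities give an absolute $c_1>0$ and a real $z_0$ such that
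$$(Q\otimes Q')(E)\le e^{-3c_1\Lambda},\qquad Q(|Z-z_0|\ge\Lambda)\le e^{-c_1\Lambda}.$$
The second bound also holds for $Q'$ with some $z_0'$.

If $Q(Z\ge0)$ and $Q'(Z'\ge0)$ are both at least $e^{-c_1\Lambda}$, the first bound proves (8). Otherwise we may assume $F(0)>c_1\Lambda$, where $F(z)=-\log Q(Z\ge z)$.

The function $F$ is convex on $\mathbb Z$. Indeed, let $\mathcal H_z$ be the set of paths with the prescribed endpoints and $h\ge g+z$. Then
$$(\mathcal H_{z-1}+1)\wedge\mathcal H_{z+1}\subseteq\mathcal H_z,\qquad(\mathcal H_{z-1}+1)\vee\mathcal H_{z+1}\subseteq\mathcal H_z+1,$$
and the Ahlswede–Daykin inequality applies.

Now $F\le1$ at $\lfloor z_0-\Lambda\rfloor$, while $F\ge c_1\Lambda$ at $\min(0,\lceil z_0+\Lambda\rceil)$. By convexity, $F$ has slope at least $c_1/3$ to the right of 0. Hence $Q(Z\ge\sqrt\ell/2\mid Z\ge0)\le e^{-c\sqrt\ell}$, which proves (8). ∎

## 6. Proof of Proposition 4

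Fix a good $s$. All probabilities in this section are conditional on it. Put $Y=|D|$. A path $Y$ has weight $2^{\#\text{zeros}}$, so comparison applies. For an excursion $e$ of $Y$, write $A_e=\sum_{k\in e}w_kY_k$.

### 6.1 Blocks

Pad the corridor on both sides with $b_k=k\bmod2$ and $w_k=0$. This changes neither $A$ nor the values of $\rho$ on $[0,K]$. Let $L_*\ge100$ be a large absolute integer, fixed in Lemma 6. Define blocks $I_i=[k_i,k_{i+1})$ by
$$k_0=-2L_*,\qquad L_i=k_{i+1}-k_i=2\lceil\max(L_*,\rho(k_i)/200)\rceil .$$
Stop after the first block lying in $[K,\infty)$. The first and last blocks have weight zero. For the others, put
$$U_i=[k_{i-1},k_{i+2}],\qquad\tau_i=W(I_i)\sqrt{L_i},\qquad\tau^2=\sum_i\tau_i^2\le CN^3 .$$
We have $\rho(k_i)\le100L_i$ and $|L_{i+1}-L_i|\le L_i/50$.

Call a block *wide* if $L_i>2L_*$. For a wide block, $\rho(k_i)\ge99L_i$. Hence $\rho\ge96L_i$ and $b\ge9\sqrt{L_i}$ on $U_i$.

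Call a block *long* if $L_i\ge10M$. For a long block and intervals $J'\subseteq J\subseteq U_i$ with $|J'|\ge M$, we have
$$W(J')\ge c\,(|J'|/|J|)^4\,W(J).\tag{9}$$
To see this, triple $J'$ about its centre until it covers $J$. By (G2), each tripling multiplies the weight by at most 29.

An *anchor* is a site $j$ with $\rho(j)=b_j^2$. Fix a site $j_i$ attaining the minimum that defines $\rho(k_i)$. It is an anchor, and $\rho$ decreases with slope 1 from $k_i$ to $j_i$.

**Lemma 6.** *Condition on any consistent collection of events $\{Y_k=0\}$ and $\{Y_k>0\}$.*

*(a) For $k\in U_i$, we have $\|Y_k\|_p\le C_p\sqrt{L_i}$.*

*(b) If no conditioned site is interior to $U_i$, then with probability at least $c$, $Y$ has zeros in the middle thirds of both $I_{i-1}$ and $I_{i+1}$.*

*Both statements remain true if we drop any constraints $Y_k\le b_k$ other than those at $j_i$ and at the two ends.*

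*Proof.* Take an even site $j'$ within distance 1 of $j_i$, and an even number $a\in[b_{j_i}+1,b_{j_i}+2]$. Then $Y_{j'}\le a$. By comparison, $Y$ is dominated by $a$ plus the concatenation of two uniform Dyck paths meeting at $j'$. Since $a\le C\sqrt{L_i}$ and $|k-j'|\le CL_i$, this proves (a), with constants independent of $L_*$.

With probability at least $1/2$, the values of $Y$ at both ends of $U_i$ are therefore at most $C\sqrt{L_i}$. Given these values $y,y'$, the path inside is dominated by a mixture of absolute values of free bridges from $y$ to $\pm y'$. The invariance principle gives (b) once $L_*$ is large. ∎

On the event in (b), let $\alpha$ be the first zero in the left middle third and $\beta$ the last zero in the right one. Given $\alpha,\beta$ and the path outside $(\alpha,\beta)$, the path inside is a free bridge conditioned on the corridor. This has the following consequence.

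> $(*)$ If the block is wide, any event on $[\alpha,\beta]$ that implies $|D|\le2\sqrt{L_i}$ there has at least its free-bridge probability.

Let $n_e$ be the number of blocks met by the excursion $e$. Apply (b) to successive disjoint triples of blocks. This shows that the excursion through a given site has $n_e\ge n$ with probability at most $Ce^{-cn}$. Expanding $A_e^2$ and using (a) with Hölder's inequality gives
$$\mathbb EA^2\le\mathbb E\sum_en_eA_e^2\le C\sum_{i,j}\tau_i\tau_je^{-c|i-j|}\le C\tau^2.\tag{10}$$
By (G3), $\tau\ge cTM^5$. In particular, $\theta_0\tau\ge cM$.

### 6.2 Fourier decay

**Lemma 7.** *For $1/\tau\le\theta\le\theta_0$, we have $|\varphi(\theta)|\le C(\theta\tau)^{-4}$.*

*Proof.* Put $\tau_*=\max\tau_i$. We prove two bounds:
$$|\varphi(\theta)|\le\exp\Big(-c\sum_i\min(1,\theta^2\tau_i^2)\Big),\tag{11}$$
$$|\varphi(\theta)|\le C\exp(-c(\theta\tau_*)^c)+CN^{-10}.\tag{12}$$
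These suffice. If $\theta\tau_*\le\sqrt{\theta\tau}$, the sum in (11) is at least $\theta\tau$. Otherwise use (12) and $\theta\tau\le CN^{3/2}$. We use throughout that $\theta w_k\le M^{-3}$, by (G1).

*Proof of (11).* Averaging over signs gives $\varphi(\theta)=\mathbb E\prod_e\cos(\theta A_e)$. For $\tau_i>0$, let $E_i$ be the event that some excursion inside $U_i$ satisfies
$$c\min(1,\theta\tau_i)\le\theta A_e\le1.$$
We show that $E_i$ has probability at least $c$, given $\alpha,\beta$ and the path outside $(\alpha,\beta)$. If the block is not long, the upper bound on $\theta A_e$ is automatic.

- *The block is not wide.* There are boundedly many allowed paths on $[\alpha,\beta]$. One of them is nonzero at the heaviest site of $I_i$.
- *The block is wide but not long.* Apply $(*)$ to the event that $D\ge\sqrt{L_i}$ on $I_i$ and $|D|\le2\sqrt{L_i}$ on $[\alpha,\beta]$.
- *The block is long.* Take the largest $\ell=2^jM\le L_i/3$ with $\theta\sqrt\ell\,W[\alpha,\alpha+3\ell)\le1$. The value $\ell=M$ qualifies. Maximality and (9) give
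$$\theta\sqrt\ell\,W[\alpha+\ell,\alpha+2\ell)\ge c\min(1,\theta\tau_i).$$
Require $|D|\le\sqrt\ell$ on $[\alpha,\alpha+3\ell]$, with $D\ge\sqrt\ell/2$ on its middle third and a zero in its last third. Also require $|D|\le2\sqrt{L_i}$ on $[\alpha,\beta]$. This event has free-bridge probability at least $c$, so $(*)$ applies.

Given the zero set outside the interior of $U_i$, the excursions avoiding that interior are independent of the rest of the path. So by Lemma 6(b), $E_i$ has probability at least $c$ given the indicators of all $E_j$ with $|j-i|\ge3$.

On $E_i$, an excursion in $U_i$ contributes a cosine of at most $1-c\min(1,\theta^2\tau_i^2)$. Multiplying over the best residue class of $i$ modulo 3 proves (11).

*Proof of (12).* Let $\tau_i=\tau_*$. We may assume that $\theta\tau_i$ exceeds a large constant, so the block is long. Choose $J\subseteq I_i$ whose length is a power of two and at least $L_i/4$, and whose interior avoids $j_i$.

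Bisect $J$ repeatedly, stopping at each piece $J'$ as soon as $\theta W(J')\sqrt{|J'|}\le1$. Every final piece has length at least $M^2/2$. By (9), applied to its parent, it satisfies $\theta W(J')\sqrt{|J'|}\ge c$. By (9) again, $1\ge c\theta\tau_i(|J'|/L_i)^{9/2}$. So there are at least $c(\theta\tau_i)^{2/9}$ pieces.

Let $\tilde{\mathbb P}$ be the law with the constraints in the interior of $J$ dropped, and let $H$ be the event that they hold. Lemma 6(b) and $(*)$ give $\tilde{\mathbb P}(H)\ge c$. Also
$$\varphi(\theta)=\tilde{\mathbb E}[e^{\mathrm i\theta A}\mathbf 1_H]/\tilde{\mathbb P}(H).$$
Under $\tilde{\mathbb P}$, condition on $D$ outside the interiors of the pieces. The pieces become independent free bridges, and $\mathbf 1_H$ factors over them.

Except with probability $O(N^{-10})$, the increment across each piece $J'$ is at most $|J'|/2$ in absolute value. Indeed, Lemma 6(a) with large $p$ bounds the increment across $J$ by $|J|/4$, and Hoeffding's inequality then applies to the pieces.

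In such a piece, of length $\ell$, pair step $j$ with step $j+\ell/2$, and condition on the sum of each pair. Each pair of opposite steps contributes an independent term $\pm W(J'')$ to the area, where $J''\subseteq J'$ has length $\ell/2$. By (9), $c\le\theta W(J'')\sqrt\ell\le1$. The expected proportion of opposite pairs is at least $3/8$. So the characteristic function of the piece has modulus at most $1-c$.

Finally, for any random variable $\zeta$ with $|\zeta|=1$ and any event $H'$,
$$|\mathbb E\zeta\mathbf 1_{H'}|\le\min\{\mathbb P(H'),\ |\mathbb E\zeta|+1-\mathbb P(H')\}\le\tfrac12(1+|\mathbb E\zeta|).$$
Each piece, with its constraints, thus contributes a factor of at most $1-c/2$. This proves (12). ∎

### 6.3 A Gaussian corridor

Let $G$ be a union of consecutive long blocks, with its right endpoint included. Put $\tau_G^2=\sum_{I_i\subseteq G}\tau_i^2$. Let $\Gamma$ be a Brownian bridge on $G$, vanishing at both ends and observed at integer times.

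**Lemma 8.** *Conditioned on $|\Gamma_k|\le b_k$ for all $k\in G$, the variable $\sum w_k\Gamma_k$ has type $C\tau_G^2$. The constant $C$ does not depend on the number of blocks.*

*Proof.* The vector $\Gamma$ is standard Gaussian for the norm $\|v\|^2=\sum(v_{k+1}-v_k)^2$ on functions vanishing at the ends of $G$. Write $w(v)=\sum w_kv_k$. We integrate out one direction of zero area near each anchor. This turns the hard walls into strict convexity.

Choose a maximal set $\mathcal I$ of indices, pairwise at least 3 apart, such that $I_i$ contains an anchor and $U_i\subseteq G$. For $i\in\mathcal I$, fix an anchor $j\in I_i$. There is a function $e_i$, supported in the interior of $U_i$, with
$$\|e_i\|=1,\qquad w(e_i)=0,\qquad e_i(j)\ge c\sqrt{L_i},\qquad\max|e_i|\le C\sqrt{L_i}.$$
To construct it, take the trapezoid on $U_i$ that equals 1 on $I_i$. Subtract the multiple of the unit tent on $I_{i+1}$ that makes the area zero, and normalize. That multiple is bounded, by (9). The functions $e_i$ are orthonormal.

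Write $\Gamma=y+\sum u_ie_i$, with $y$ orthogonal to every $e_i$. Then $w(\Gamma)=w(y)$. The corridor confines $y$ to a convex set and each $u_i$ to an interval $[\alpha_i(y),\beta_i(y)]$.

Here $\alpha_i$ is a maximum, and $\beta_i$ a minimum, of affine functions $(\pm b_k-y_k)/e_i(k)$ with $k\in U_i$. The constraint at the anchor gives $\beta_i-\alpha_i\le2b_j/e_i(j)\le C$. On its convex support, the density of $y$ is proportional to $e^{-V(y)}$, where
$$V(y)=\tfrac12\|y\|^2+\sum_{i\in\mathcal I}\Psi(\alpha_i(y),\beta_i(y)),\qquad\Psi(\alpha,\beta)=-\log\int_\alpha^\beta e^{-u^2/2}du.$$

Let $f$ be the standard normal density conditioned on $[\alpha,\beta]$, and let $\bar u=f(\alpha)-f(\beta)$ be its mean. Direct differentiation shows that the Hessian of $\Psi$ in direction $(\dot\alpha,\dot\beta)$ is
$$f(\alpha)f(\beta)(\dot\alpha-\dot\beta)^2+f(\alpha)(\bar u-\alpha)\dot\alpha^2+f(\beta)(\beta-\bar u)\dot\beta^2 .$$
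Both $\bar u-\alpha$ and $\beta-\bar u$ are at least $1/(2\max f)$. When $\beta-\alpha\le C$, we also have $\max(f(\alpha),f(\beta))\ge c\max f$. So the Hessian is at least $c\min(\dot\alpha^2,\dot\beta^2)$.

Along a line with direction $v$, the functions $\alpha_i,\beta_i$ are piecewise affine, with slopes of the form $-v_k/e_i(k)$. Their kinks only add convexity to $V$, because $\Psi$ increases in $\alpha$ and decreases in $\beta$. So, as a distribution, the second derivative of $V$ along the line is at least $c\sum_i\epsilon_i^2$, where
$$\epsilon_i^2=\sum_{k\in I_i}(v_{k+1}-v_k)^2+\mathbf 1_{i\in\mathcal I}\,\frac{\min_{U_i}v^2}{L_i}.$$

We next bound $w(v)$ by the same quantity. Start at $k_i$ and move towards $j_i$, stopping at $j_i$ or at an end of $G$. Along the way $\rho$ decreases with slope 1, and each block has length comparable to $\rho$. So the block lengths decay geometrically.

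By maximality of $\mathcal I$, we stop within a bounded number of blocks of either an end of $G$, where $v=0$, or a block indexed by $\mathcal I$. Applying Cauchy–Schwarz on each block gives
$$\max_{I_i}|v|\le C\sqrt{L_i}\sum_{i'}e^{-c|i-i'|}\epsilon_{i'}.$$
Multiplying by $W(I_i)$ and summing gives $w(v)^2\le C\tau_G^2\sum\epsilon_i^2$.

Hence $V(y)-w(y)^2/(2C\tau_G^2)$ is convex for a suitable $C$. Prékopa's theorem completes the proof. ∎

### 6.4 The limit law

**Lemma 9.** *Along any sequence of good corridors with $N\to\infty$, every weak limit of $A/\tau$ has type $C$.*

*Proof.* Fix a large integer $R$. Call $k_i$ a *cut* if $i$ lies in a chosen residue class modulo $R$. Let $Y^0,A^0$ refer to the corridor pinned to zero at the cuts.

Couple $Y^0\le Y$ by revealing sites one at a time, using comparison at each step. Reveal the cuts first. Continue as long as some revealed site with $Y>0$ has an unrevealed neighbour.

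The remaining intervals contain no cuts and are bounded by common zeros. On them, take the two paths and their signs to be equal. Give all other excursions independent signs. Then
$$\mathbb E(A-A^0)^2\le2\,\mathbb E\sum_{e\text{ containing a cut}}A_e^2.$$
An excursion contains a cut for at most $n_e$ residue classes. By (10), some class gives $\mathbb E(A-A^0)^2\le C\tau^2/R$.

Now $A^0=\sum_GA_G$ is a sum of independent symmetric variables, one for each group $G$ of at most $R$ blocks between cuts. Keep $R$ fixed and let $N\to\infty$.

*Groups containing a block that is not long.* Such a group has length at most $C_RM$, so $|A_G|\le C_RTM^3=o(\tau)$. By Lindeberg's theorem, the sum over these groups, divided by $\tau$, converges along a subsequence to a possibly degenerate Gaussian. Its variance is at most $C$, since $\mathbb E(A^0)^2\le C\tau^2$.

*Groups of long blocks.* Let $L$ be the smallest block length in such a group. Then $|G|\le C_RL$, and $b\ge9\sqrt L$ on $G$. Let $H_u$ be the event that $|\Gamma|\le ub$ on $G$.

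We have $\mathbb P(H_{1/2})\ge c_R$, and $\log\mathbb P(H_u)$ is concave by Prékopa's theorem. Hence $\mathbb P(H_{1+\eta}\setminus H_{1-\eta})\le C_R\eta$ for small $\eta$.

By the invariance principle, a free bridge and $\Gamma$ can be coupled within $o(\sqrt L)$ with probability $1-o(1)$. Their corridor events then differ with probability $o(1)$, and each has probability at least $c_R/2$. So the conditioned paths can also be coupled within $o(\sqrt L)$ in probability. The same holds in $L^2$, because their maxima divided by $\sqrt L$ have bounded fourth moments.

Since $W(G)\sqrt L\le\sqrt R\,\tau_G$, the variable $A_G$ is within $o(\tau_G)$ in $L^2$ of the variable in Lemma 8, uniformly in $G$. Take these couplings independently. The errors are centred, so their sum is $o(\tau)$ in $L^2$.

Types add under independent sums. So every limit of $A/\tau$ can be coupled within $C/\sqrt R$ in $L^2$ with a variable of type $C$, where $C$ does not depend on $R$. Let $R\to\infty$. ∎

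### 6.5 Conclusion

Suppose Proposition 4 fails along a sequence with $N\to\infty$. By (10), we may assume that $A/\tau$ converges weakly.

Since $\theta_0\tau\to\infty$, Lemma 7 shows that the limiting characteristic function is $O(|u|^{-4})$. So the limit has an even $C^2$ density $f$. By Lemma 9, $f(0)>0$ and $f''(0)\le-f(0)/C<0$.

Substitute $\theta=u/\tau$. Lemma 7 and dominated convergence give
$$\tau\int_{-\theta_0}^{\theta_0}\cos(j\theta)\varphi(\theta)\,d\theta\to2\pi f(0)>0\qquad(j=0,1),$$
$$\tau^3\int_{-\theta_0}^{\theta_0}(1-\cos2\theta)\varphi(\theta)\,d\theta\to-4\pi f''(0)>0 .$$
As $\tau\le CN^{3/2}$, all three integrals eventually exceed $N^{-5}$, a contradiction. This proves Proposition 4 and completes the proof of Theorem 1. ∎
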